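\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{SC}{Slice Cable Conjecture}
\newtheorem*{repmain}{Theorem \ref{thm:main}}
\newtheorem*{repsharp}{Theorem \ref{thm:sharp}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[At most one slice cable]{A knot that is not algebraically slice\\ has at most one slice cable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miyazaki asked whether a cable of a non-slice knot can be slice, and Meier conjectured that it cannot. We prove that if $J$ is not algebraically slice, then among $J$ and all of its cables at most one knot has finite order in the topological concordance group. In particular, if $J$ has finite order, then each of its cables has infinite order. The obstruction is a von Neumann signature that measures twisting along the longitude of the companion. The theorem holds in every homology sphere, and we show that it is sharp in that generality.
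\end{abstract}

\maketitle

\section{Introduction}

Cabling is the most elementary satellite operation, yet it is not known whether it can turn a non-slice knot into a slice knot. We write $J_{p,q}$ for the $(p,q)$--cable of $J$, where $p\geq 2$ is the winding number. The $(p,\pm1)$--cables of a slice knot are slice, and no cable with $|q|\geq2$ is slice. What remains is the following statement, raised as a question by Miyazaki \cite[Question 3]{Miy} and conjectured by Meier \cite{Meier} in his study of reducible surgeries on slice knots.

\begin{SC}
If some cable of $J$ is slice, then $J$ is slice.
\end{SC}

If $J_{p,\pm1}$ is slice, then $J$ is slice in a $\Z[1/p]$--homology ball \cite{CDR}. In the smooth case the Heegaard Floer invariants $\tau$, $\varepsilon$ and $V_0$ of $J$ vanish \cite{Hom,Meier}. The difficulty is that some rationally slice knots are not even algebraically slice. The standard examples are strongly negative amphichiral \cite{Kaw}, and the simplest is the figure-eight knot, whose $(2k,1)$--cables \emph{are} algebraically slice.

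Miyazaki \cite{Miy} proved the homotopy-ribbon version of the conjecture for fibered knots. More recently, gauge theory and Floer homology have been used to treat the odd cables of the figure-eight knot \cite{HKPS}, then its $(2,1)$--cable \cite{DKMPS}, and finally all of its cables: Kang, Park and Taniguchi \cite{KPT} showed that these have infinite order in the smooth concordance group. Together with \cite{KP}, their argument covers an infinite family of Floer thin knots of order two.

Our main result applies to every knot that is not algebraically slice. From now on, slice disks and concordances are only required to be locally flat, so the conclusions hold in the smooth category as well.

\begin{theorem}\label{thm:main}
Let $J$ be a knot that is not algebraically slice. Among $J$ and its cables $J_{p,q}$, at most one knot has finite order in the topological concordance group.
\end{theorem}

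\begin{corollary}\label{coro:torsion}
Suppose that $J$ has finite order in the topological concordance group and is not algebraically slice. Then every cable of $J$ has infinite order in that group.
\end{corollary}

For example, the conjecture holds for every negative amphichiral knot that is not algebraically slice, and the theorem of \cite{KPT} extends from the figure-eight knot to all such knots.

Here is the idea of the proof. Let $\mu$ and $\ell$ be the meridian and longitude of $J$. In the exterior of $J_{p,\pm1}$, the Seifert fiber of the cable space is $\mu\pm p\ell$. For fibered knots this twisting is visible in the monodromy, which is where Miyazaki finds his obstruction. We show that it also contributes about $\pm p/3$ to a von Neumann signature, provided that $\ell$ survives in the coefficient group. The rest of the signature comes from the exterior of $J$, and we cannot compute it. However, given two slice disks, we construct coefficient systems on their exteriors that agree on the exterior of $J$ and in which $\ell$ survives. The unknown terms then cancel.

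The proof works for knots in any integer homology sphere, with disks taken in integer homology balls. In that setting the exception allowed by Theorem \ref{thm:main} does occur, and the analogue of the conjecture is false.

\begin{theorem}\label{thm:sharp}
Let $Y$ be the result of $(-1/2)$--surgery on the figure-eight knot, and let $J\subset Y$ be the core of the surgery. Then $J$ is not algebraically slice, but $J_{2,1}$ bounds a smooth disk in an integer homology ball with boundary $Y$.
\end{theorem}

We do not prove the full conjecture. Theorem \ref{thm:main} says nothing about algebraically slice companions, and it leaves one cable undecided when $J$ has infinite order. By Theorem \ref{thm:sharp}, excluding that cable requires a property of $S^3$ beyond its homology. Davis \cite{Davis} has shown that no term of the solvable filtration distinguishes knots in homology spheres from knots in $S^3$.

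\section{Von Neumann signatures}\label{sec:rho}

All manifolds in this section are compact and oriented. To a closed three-manifold $M$ and a homomorphism $\phi$ from $\pi_1(M)$ to a countable group, Cheeger and Gromov \cite{ChG} associate a real number $\rho(M,\phi)$, the difference between the von Neumann and ordinary $\eta$--invariants. We use the following standard properties; see \cite{ChG,COT,CO}, and \cite{AS} for (5).
\begin{enumerate}
\item The number $\rho(M,\phi)$ depends only on $\ker\phi$, and $\rho(-M,\phi)=-\rho(M,\phi)$.
\item If $\phi$ extends over a four-manifold $Z$ with $\partial Z=M$, then $\rho(M,\phi)=\sigma^{(2)}(Z,\phi)-\sigma(Z)$. Each signature is bounded in absolute value by the dimension of the corresponding cokernel of $H_2(\partial Z)\to H_2(Z)$.
\item Suppose that $\chi\colon\pi_1(M)\to\Z_d$ is onto and factors through the image of $\phi$. The associated cover $M_\chi$ satisfies
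$$\rho(M_\chi,\phi)=d\,\rho(M,\phi)-d\,\rho(M,\chi).$$
\item If $M$ is the zero-surgery on a knot $K$, then $d\,\rho(M,\chi)=\sum_{\zeta^d=1}\sigma_K(\zeta)$, where $\sigma_K$ is the Levine--Tristram signature.
\item If $d=2$ and the deck transformation extends to a smooth involution $\tau$ of a four-manifold bounded by $M_\chi$, with fixed surface $S$, then $2\rho(M,\chi)=\pm(\operatorname{sign}(\tau)-S\cdot S)$.
\end{enumerate}
We omit $\phi$ from the notation when it is understood. A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients.

\begin{proposition}[{\cite[Theorem 4.2]{COT}}]\label{prop:COT}
If $W$ is the exterior of a slice disk and $\phi$ is a homomorphism from $\pi_1(W)$ to a PTFA group, then $\rho(\partial W,\phi)=0$.
\end{proposition}

Our goal in this section is a cabling formula for $\rho$. We begin with a case of Wall's additivity theorem \cite{Wall} in which there is no correction term.

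\begin{lemma}\label{lemma:three}
Let $A_1,A_2,A_3$ be connected three-manifolds with the same oriented torus boundary $T$, and suppose that an essential curve $\ell\subset T$ is null-homologous in each of them. If $\phi$ is defined on $\pi_1(A_1\cup A_2\cup A_3)$ and has infinite image on $\pi_1(T)$, then
$$\rho(A_1\cup-A_3)=\rho(A_1\cup-A_2)+\rho(A_2\cup-A_3).$$
\end{lemma}

\begin{proof}
Form $Z$ by attaching the $A_i\times I$ to alternate sides of the product of $T$ with a hexagon. Its boundary components are the three manifolds $A_i\cup-A_{i+1}$. By Mayer--Vietoris, the cokernel of $\bigoplus H_2(A_i)\to H_2(Z)$ consists of the triples $(x_1,x_2,x_3)$ in $H_1(T)$ such that $\sum x_i=0$ and $x_i$ dies in $A_i$. With von Neumann coefficients, $H_1(T)$ has dimension zero. With rational coefficients, these triples are spanned by $(\ell,-\ell,0)$ and $(0,\ell,-\ell)$, which come from closed surfaces in $\partial Z$. So both signatures of $Z$ vanish.
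\end{proof}

By a \emph{graded group} we mean a countable torsion-free group $\Gamma$ with a homomorphism $\nu\colon\Gamma\to\Q$. Amalgamating two graded groups along a subgroup on which the gradings agree gives a graded group that contains both. In the rest of this section, $\phi$ takes values in a graded group.

\begin{lemma}\label{lemma:product}
Let $\Sigma$ be a closed surface. If $\nu\phi$ vanishes on $\pi_1(\Sigma)$ but not on the circle factor, then $\rho(\Sigma\times S^1,\phi)=0$.
\end{lemma}

\begin{proof}
The kernel of $\phi$ lies in $\pi_1(\Sigma)$, so reflection of the circle preserves it. Apply (1).
\end{proof}

A \emph{knot manifold} is a connected three-manifold $A$ with torus boundary, together with a basis $\mu,\ell$ of $\pi_1(\partial A)$ in which $\ell$ is null-homologous in $A$. The basis is oriented like the meridian and longitude of a knot exterior. Suppose that $\phi\colon\pi_1(A)\to\Gamma$ has $\nu\phi(\mu)\neq0$. Since $\nu\phi(\ell)=0$, either $\phi(\ell)=1$ or $\phi$ is injective on $\pi_1(\partial A)$.

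Let $F$ be a once-punctured torus. Let $D_k$ be a copy of $F\times S^1$, attached to $A$ so that $\partial F$ goes to $\ell$ and the circle factor goes to $\mu+k\ell$. Extend $\phi$ over $A\cup D_k$, with values in a larger graded group, so that $\nu\phi$ vanishes on $\pi_1(F)$. There is always a \emph{standard} such extension: if $\phi(\ell)=1$, send $\pi_1(F)$ to the identity, and otherwise amalgamate $\Gamma$ with $\pi_1(D_k)$ along $\pi_1(\partial A)$. Define
$$R_k(A,\phi)=\rho(A\cup D_k,\phi).$$
This does not depend on the extension. Indeed, given two extensions, we amalgamate their targets along $\Gamma$. By Lemma \ref{lemma:three}, the two values differ by $\rho(-D_k\cup D_k)$, which is zero by Lemma \ref{lemma:product}. Conjugating $\phi$ does not change $R_k$.

\begin{lemma}\label{lemma:sum}
Let $P$ be a connected surface. Let $M$ be a closed manifold obtained by attaching knot manifolds $A_1,\dots,A_n$ to $P\times S^1$, so that the components of $\partial P$ go to the $\ell_i$ and the circle factor goes to each $\mu_i+k\ell_i$. If $\nu\phi$ vanishes on $\pi_1(P)$ but not on the circle factor, then $\rho(M,\phi)=\sum_iR_k(A_i,\phi)$.
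\end{lemma}

\begin{proof}
The curve $\ell_1$ is null-homologous on both sides of $\partial A_1$. By Lemma \ref{lemma:three}, replacing $A_1$ with $-D_k$ subtracts $R_k(A_1)$ from $\rho$. The new manifold has the same form, with $P\cup F$ in place of $P$. After $n$ such steps, Lemma \ref{lemma:product} applies.
\end{proof}

The next lemma is the source of the obstruction. It amounts to computing $\rho$ for the mapping torus of a separating Dehn twist. Invariants of this kind were studied by Cochran, Harvey and Horn \cite{CHH}.

\begin{lemma}\label{lemma:twist}
There is a universal constant $c$, with $|c|=1/3$, such that
$$R_k(A,\phi)-R_0(A,\phi)=\begin{cases}ck&\text{if }\phi(\ell)\neq1,\\ 0&\text{if }\phi(\ell)=1.\end{cases}$$
\end{lemma}

\begin{proof}
Use the standard extensions. By Lemma \ref{lemma:three}, we have $R_{j+k}-R_j=\rho(Y_k,\phi)$, where $Y_k=-D_j\cup D_{j+k}$. The manifold $Y_k$ depends only on $k$: it is the mapping torus of the $k$th power of a separating twist on a surface of genus two.

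Suppose that $\phi(\ell)=1$. Then $\phi$ has the same kernel as the bundle projection $\pi_1(Y_k)\to\Z$. The twist extends over a handlebody; let $Z$ be the mapping torus of the extension. The infinite cyclic cover of $Z$ has finite-dimensional homology, so the $L^2$--Betti numbers vanish. Also, $H_2(Z;\Q)$ is spanned by tori $\alpha\times S^1$ in the two copies of $F\times S^1$. Hence $\rho(Y_k,\phi)=0$.

Suppose that $\phi(\ell)\neq1$. Then $\phi$ is injective on $\pi_1(Y_k)$, so $R_{j+k}-R_j$ is a function of $k$ alone. It is therefore additive, and equal to $ck$ for a universal constant $c$.

To find $c$, let $k>0$, and let $N_k$ be the torus bundle with monodromy $\mu\mapsto\mu+k\ell$, $\ell\mapsto\ell$. Attach $T^2\times I\times I$ to $(Y_0\sqcup N_k)\times I$, along neighborhoods of the separating torus in $Y_0$ and of a fiber in $N_k$. This gives a cobordism to $Y_{\pm k}$ with two relative two-cells. Take as coefficients its fundamental group $\pi_1(Y_0)*_{\Z^2}\pi_1(N_k)$, graded so that $\nu(\mu)=1$ and $\nu$ vanishes on both copies of $\pi_1(F)$. Then $\rho(Y_0)=0$. Applying what we have proved to $A=-D_0$, for which $R_0=0$, gives $\rho(Y_{\pm k})=\pm ck$. So by (2), the number $f(k)=\rho(N_k,\mathrm{id})$ satisfies
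$$\bigl|\,|f(k)|-|c|k\,\bigr|\leq4.$$

With a suitable orientation, $N_k$ is the circle bundle over the torus with Euler number $k$. Unwrapping the base gives a double cover $N_{2k}\to N_k$, whose deck transformation extends freely over the disk bundle. Unwrapping the fiber gives a double cover $N_k\to N_{2k}$, whose deck transformation extends with the zero section as its fixed set. By (3) and (5),
$$f(2k)=2f(k)\pm1\qquad\text{and}\qquad f(k)=2f(2k)\pm(k-1).$$
Thus $3|f(k)|$ differs from $k-1$ by at most two, and $|c|=1/3$.
\end{proof}

Associate intervals to $J$ and its $(p,\pm1)$--cables by
$$I(J)=\{0\},\qquad I(J_{p,\pm1})=\pm[\,p-1/p,\ p\,].$$
These intervals are pairwise disjoint.

\begin{proposition}\label{prop:formula}
Let $K$ be $J$ or $J_{p,\pm1}$, and let $M$ be the zero-surgery on the connected sum of $n$ copies of $K$. Let $E_1,\dots,E_n\subset M$ be the copies of the exterior of $J$, with longitudes $\ell_i$. If $\nu\phi\neq0$ and $\phi(\ell_i)\neq1$ for all $i$, then
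$$\rho(M,\phi)=\sum_{i=1}^nR_0(E_i,\phi)+nc\,\theta\qquad\text{for some }\theta\in I(K).$$
\end{proposition}

\begin{proof}
The manifold $M$ is obtained from the product of an $n$--holed sphere with $S^1$ by attaching $n$ copies of the exterior of $K$, the circle factor being the meridian. When $K=J$, the formula is Lemma \ref{lemma:sum}.

Let $K=J_{p,q}$ with $q=\pm1$, and let $m,\lambda$ be its meridian and longitude. The cable space is the mapping torus of an order $p$ diffeomorphism of a planar surface $P$, whose boundary consists of $\lambda$ and $p$ copies of $\ell$. Its regular Seifert fiber, suitably oriented, is $\mu+qp\,\ell$ on one boundary torus and $pm+q\lambda$ on the other.

Let $B_i$ be the $p$--fold cyclic cover of the $i$th copy of the exterior of $K$, regarded as a knot manifold with basis $pm,\lambda$. It consists of $P\times S^1$ and $p$ copies of $E_i$, on which the restrictions of $\phi$ are conjugate. Lemma \ref{lemma:sum}, applied to $B_i\cup D_q$, gives $R_q(B_i)=pR_{qp}(E_i)$. By Lemma \ref{lemma:twist},
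$$R_0(B_i)=pR_0(E_i)+cq(p^2-\delta_i),$$
where $\delta_i=0$ if $\phi$ kills the longitude of $B_i$, and $\delta_i=1$ otherwise.

By Lemma \ref{lemma:sum} again, the $p$--fold cyclic cover of $M$ has invariant $\sum_iR_0(B_i)$. Since $\nu\phi$ is a nonzero multiple of the abelianization, (3) applies to this cover. If $\zeta^p=1$, then $\sigma_K(\zeta)=\sigma_J(\zeta^p)=0$ by \cite{Lit}. So (3) and (4) give $p\,\rho(M,\phi)=\sum_iR_0(B_i)$, and we take $\theta$ to be the average of the numbers $q(p-\delta_i/p)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first dispose of the cables with $|q|\geq2$. This case is known, and the choice of root below is taken from \cite{Meier}.

\begin{lemma}\label{lemma:q}
If $|q|\geq2$, then $J_{p,q}$ has infinite order.
\end{lemma}

\begin{proof}
Let $q_1$ be a prime dividing $q$, and let $\xi=e^{2\pi i/pq_1}$. Then $\xi$ is a simple root of $\Delta_{T_{p,q}}$. Since $\xi^p$ has prime order, it is not a root of $\Delta_J$. So $\xi$ is a simple root of the Alexander polynomial $\Delta_J(t^p)\Delta_{T_{p,q}}(t)$ of the cable, and the signature function jumps at $\xi$.
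\end{proof}

Now let $K$ and $K'$ be knots from the list $J,\ J_{2,\pm1},\ J_{3,\pm1},\dots$, with winding numbers $p$ and $p'$. The winding number of $J$ itself is one. Suppose that the $n$--fold sums of both are slice, with disk exteriors $W$ and $W'$. Each of $\partial W$ and $\partial W'$ contains $n$ copies of the exterior $E$ of $J$. Identify them in pairs to form the space
$$X=W\cup_{E_1\sqcup\dots\sqcup E_n}W'.$$
Most of this section is devoted to the following statement.

\begin{proposition}\label{prop:system}
If $J$ is not algebraically slice, there is a homomorphism $\phi$ from $\pi_1(X)$ to a graded group such that the images of $\pi_1(W)$ and $\pi_1(W')$ are PTFA, and such that $\nu\phi(\mu_i)=1$ and $\phi(\ell_i)\neq1$ for all $i$.
\end{proposition}

We recall the facts about infinite cyclic covers that we need. Let $V=H^1(\wt E;\Q)$, with deck transformation $t$. The space $V$ is annihilated by $\Delta_J(t)$. If $\alpha_j,\beta_j$ is a symplectic basis for a Seifert surface lifted to $\wt E$, then
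\begin{equation}\label{eqn:form}
\langle x,y\rangle=\sum_j\bigl(x(\alpha_j)y(\beta_j)-x(\beta_j)y(\alpha_j)\bigr)
\end{equation}
is a nonsingular, $t$--invariant, skew-symmetric form on $V$ \cite{Mil}. The knot $J$ is algebraically slice if and only if this form has a $t$--invariant Lagrangian \cite{Lev}.

The rational homology of $\wt W$ is finite-dimensional, and by Milnor duality \cite{Mil} the image of $H^1(\wt W;\Q)$ in $H^1(\partial\wt W;\Q)$ is a Lagrangian for the cup product. Write $m$ for the deck transformation of $\wt W$. If $a$ is a power of two, then the $a$--fold cyclic cover of $W$ is a rational homology circle \cite{CG}, so
\begin{equation}\label{eqn:two}
m^a-1\ \text{ is invertible on }\ H^2(\wt W;\Q).
\end{equation}

This can fail for $m^p-1$, so we must treat the odd part of $p$ separately. Write $p=au$ and $p'=a'u'$, where $a,a'$ are powers of two and $u,u'$ are odd. A bar denotes the involution $t\mapsto t^{-1}$. We assume from here on that $J$ is not algebraically slice.

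\begin{lemma}\label{lemma:odd}
There are a number field $\F$ and an element $s\in\F[t^{\pm1}]/(\Delta_J)$ such that $s^{uu'}=t$ and $s\bar s=1$, and such that $V_\F=V\otimes\F$ has no $t$--invariant Lagrangian.
\end{lemma}

\begin{proof}
The ring $\Qb[t^{\pm1}]/(\Delta_J)$ is a product of local rings, one for each root of $\Delta_J$. In each of them the equation $s^{uu'}=t$ has exactly $uu'$ solutions. Since $\Delta_J(\pm1)\neq0$, the involution exchanges these local rings in pairs. The number of solutions to both equations is therefore a power of $uu'$, and so it is odd. Some Galois orbit of solutions has odd size, which gives a solution over a field $\F=\Q(\xi)$ of odd degree $2e+1$.

For the last assertion we use Scharlau's transfer \cite{Sch}. Define a linear map $g\colon\F\to\Q$ by $g(1)=1$ and $g(\xi^j)=0$ for $1\leq j\leq2e$. An invariant Lagrangian $L\subset V_\F$ would also be a Lagrangian for the nonsingular rational form $g\langle\ ,\ \rangle$. The subspace $Q=V\otimes\operatorname{span}_\Q(\xi,\dots,\xi^e)$ is invariant and isotropic for this form, and $Q^\perp/Q\cong V$. The image of $L\cap Q^\perp$ would then be an invariant Lagrangian in $V$.
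\end{proof}

The complement of the $E_i$ in $\partial W$ fibers over the circle, with fiber a sphere with $np$ holes. By Mayer--Vietoris, $H^1(\partial\wt W;\F)$ is the orthogonal sum of $np$ copies of $V_\F$, one for each component of the preimage of the $E_i$. Choose a component $\wt E_i$ over each $E_i$, and record a class $y$ by its \emph{entries}
$$y_{i,j}=(m^jy)|_{\wt E_i}\in V_\F\qquad(1\leq i\leq n,\ j\in\Z).$$
These are subject only to the relations $y_{i,j+p}=t\,y_{i,j}$.

Set $r=s^{u'}$, so that $r^u=t$. Acting on entries, $r$ is an isometry and a Laurent polynomial in $m^p$. Thus $r^{-1}m^a$ is an isometry of finite order that preserves the image of $H^1(\wt W;\F)$. Its fixed space is defined by $y_{i,j+a}=r\,y_{i,j}$. The entries with $0\leq j<a$ identify this space with $V_\F^{na}$, with the form multiplied by $u$. Let
$$\cL\subset V_\F^{na}$$
be the set of fixed classes that extend over $\wt W$. The fixed space is an orthogonal summand, and the image of $H^1(\wt W;\F)$ splits accordingly. Hence $\cL$ is an $m$--invariant Lagrangian in $V_\F^{na}$. Define $\cL'\subset V_\F^{na'}$ from $W'$ in the same way, using $r'=s^u$.

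\begin{lemma}\label{lemma:U}
There are $t$--invariant subspaces $U_1,\dots,U_n\subset V_\F$, none of them isotropic, with the following property. For every $i$ and every $x\in U_i$, there is a class $y\in\cL$ with $y_{i,0}=x$ and $y_{k,j}\in U_k$ for all $k$ and $j$. The same holds for $\cL'$.
\end{lemma}

\begin{proof}
Let $S=(S_1,\dots,S_n)$ be a tuple of $t$--invariant subspaces of $V_\F$ that are coisotropic, meaning that $S_k^\perp\subset S_k$. Fix $i$, and let $C\subset V_\F^{na}$ be defined by the conditions $y_{k,j}\in S_k$, for $0\leq j<a$ and $(k,j)\neq(i,0)$. Put
$$\Psi(S)_i=\{y_{i,0}:y\in\cL\cap C\}.$$
This subspace is $t$--invariant, and we claim that it is coisotropic. Suppose that $v$ is orthogonal to it. The vector with $v$ in position $(i,0)$ and zeros elsewhere lies in $(\cL\cap C)^\perp=\cL+C^\perp$. Every element of $C^\perp$ lies in $C$ and has zero in position $(i,0)$. So the $\cL$--summand lies in $C$ and has $v$ in that position, which proves the claim.

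Define $\Psi'$ from $\cL'$ in the same way. Both operations preserve inclusions. Iterating $\Psi\Psi'$ on $(V_\F,\dots,V_\F)$ gives a decreasing sequence, which stabilizes. We obtain coisotropic tuples $S$ and $S'$ with $S=\Psi(S')$ and $S'=\Psi'(S)$. Let $U_i=S_i\cap S_i'$.

Let $x\in U_i$. Since $x\in\Psi(S')_i$ and $x\in S_i'$, there is a class $y\in\cL$ with $y_{i,0}=x$ and $y_{k,j}\in S'_k$ for all $k$ and $j$. Each $m^jy$ also belongs to $\cL$ and has all of its entries in the $S_k'$. Hence $y_{k,j}\in\Psi(S')_k=S_k$, and so $y_{k,j}\in U_k$. The argument for $\cL'$ is symmetric.

Finally, suppose that $U_i$ is isotropic. Then so is $U_i+S_i^\perp$, and
$$(U_i+S_i^\perp)^\perp=(S_i^\perp+S_i'^\perp)\cap S_i=S_i^\perp+(S_i'^\perp\cap S_i)\subset S_i^\perp+U_i.$$
So $U_i+S_i^\perp$ is an invariant Lagrangian, contrary to Lemma \ref{lemma:odd}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
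Let $G$ be the fundamental group of the graph of groups with vertex groups $H_1(W)$ and $H_1(W')$ and edge groups $H_1(E_i)$. These groups are infinite cyclic, and the edge maps are multiplication by $p$ and by $p'$. So $G$ is torsion-free, the element $\mu=m^p=(m')^{p'}$ is central, and there is a homomorphism $\nu\colon G\to\Q$ with $\nu(\mu)=1$.

Let $N$ be the kernel of the natural surjection $\pi_1(X)\to G$. Let $H$ be the Heisenberg group of unipotent upper triangular $3\times3$ matrices over $\Qb$, and let $N_0$ be the intersection of the kernels of all homomorphisms $N\to H$. Then $N_0$ is characteristic in $N$, and $N/N_0$ is torsion-free and nilpotent. Let $\phi$ be the projection onto $\Gamma=\pi_1(X)/N_0$, graded by $\nu$. The images of $\pi_1(W)$ and $\pi_1(W')$ each have a torsion-free nilpotent normal subgroup with quotient $\Z$, so they are PTFA. It remains to find, for each $i$, a homomorphism $N\to H$ that does not kill $\ell_i$.

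Let $\wt X$ be the cover of $X$ with fundamental group $N$. It is a tree of spaces over the Bass--Serre tree of $G$. The vertex spaces $X_v$ are copies of $\wt W$ and $\wt W'$, and the edge spaces $X_e$ are copies of $\wt E$. The central element $\mu$ preserves each of these spaces and acts as $t$ on the edge spaces. With coefficients in $\Qb$, there is a $\mu$--equivariant exact sequence
$$0\to H^1(\wt X)\to\prod_vH^1(X_v)\to\prod_eH^1(X_e)\to H^2(\wt X)\to\prod_vH^2(X_v).$$

For a root $\omega$ of $\Delta_J$, let $U_k(\omega)$ be the generalized $\omega$--eigenspace of $t$ in $U_k\otimes\Qb$. Suppose that we are given a class in $U_k(\omega)$ on an edge space over $E_k$. We can extend it over the adjacent copy of $\wt W$ as follows. Take the element of $\cL\otimes\Qb$ provided by Lemma \ref{lemma:U}, and project it to the generalized $\omega$--eigenspace of $t$. The result is a generalized eigenvector of $m^a$ with eigenvalue $r(\omega)$, so it lifts to a generalized eigenvector in $H^1(\wt W)$ with the same eigenvalue. The restriction of this lift to any edge space over $E_j$ lies in $U_j(\omega)$. The same procedure applies to $\wt W'$. We can therefore continue outward through the tree and obtain a class in $H^1(\wt X)$. There are only two types of vertex space, so this class is annihilated by a power of $\mu-\omega$.

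Since $U_i$ is not isotropic, there are a root $\omega$ and classes $x\in U_i(\omega)$ and $y\in U_i(\omega^{-1})$ with $\langle x,y\rangle\neq0$. Place them on one edge space over $E_i$, and extend both over $\wt X$ as above. We claim that $x\cup y=0$.

On each copy of $\wt W$, the class $x\cup y$ is a generalized eigenvector of $m^a$ with eigenvalue $r(\omega)r(\omega^{-1})=1$. It vanishes there by \eqref{eqn:two}, and likewise on each copy of $\wt W'$. By the exact sequence, $x\cup y$ is annihilated by $\Delta_J(\mu)$. It is also annihilated by a power of $\mu-1$. Since $\Delta_J(1)\neq0$, the claim follows.

As $H^2(N)$ injects into $H^2(\wt X)$, there is a homomorphism $N\to H$ whose superdiagonal entries are $x$ and $y$. The longitude $\ell_i$ is the product of the commutators $[\alpha_j,\beta_j]$. By \eqref{eqn:form}, its image is the central matrix with corner entry $\langle x,y\rangle\neq0$.
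\end{proof}

\begin{repmain}
Let $J$ be a knot that is not algebraically slice. Among $J$ and its cables $J_{p,q}$, at most one knot has finite order in the topological concordance group.
\end{repmain}

\begin{proof}
Suppose that two different members $K$ and $K'$ of this family have finite order. By Lemma \ref{lemma:q}, each is $J$ or a $(p,\pm1)$--cable. Choose $n$ so that the $n$--fold sums of both are slice, and let $\phi$ be given by Proposition \ref{prop:system}. By Propositions \ref{prop:COT} and \ref{prop:formula}, there are $\theta\in I(K)$ and $\theta'\in I(K')$ with
\begin{align*}
0=\rho(\partial W,\phi)&=\sum_iR_0(E_i,\phi)+nc\,\theta,\\
0=\rho(\partial W',\phi)&=\sum_iR_0(E_i,\phi)+nc\,\theta'.
\end{align*}
The two sums are equal, because the two restrictions of $\phi$ to each $\pi_1(E_i)$ are conjugate. Since $c\neq0$, we get $\theta=\theta'$. This is impossible, as $I(K)$ and $I(K')$ are disjoint.
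\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:proof2}

The construction adapts the twisted interval bundle that Kawauchi \cite{Kaw} used to produce rational slice disks. We apply it to the knot exterior rather than to the zero-surgery, and we choose the meridian so as to cancel the twisting found in Section \ref{sec:rho}.

\begin{repsharp}
Let $Y$ be the result of $(-1/2)$--surgery on the figure-eight knot, and let $J\subset Y$ be the core of the surgery. Then $J$ is not algebraically slice, but $J_{2,1}$ bounds a smooth disk in an integer homology ball with boundary $Y$.
\end{repsharp}

\begin{proof}
Let $E$ be the exterior of the figure-eight knot, with meridian $\mu_0$ and longitude $\ell$. Then $E$ is also the exterior of $J$, whose meridian is $\mu=\mu_0-2\ell$. Since $\Delta_J(t)=t^2-3t+1$ is irreducible, $J$ is not algebraically slice.

The zero-surgery on $J_{2,1}$ is $E\cup C$, where $C$ is Seifert fibered over the disk with two exceptional fibers of order two. So $C$ is the orientable interval bundle over the Klein bottle. Its regular fiber is attached to $\mu+2\ell=\mu_0$, and its rational longitude is attached to $\ell$. These two slopes determine $E\cup C$, since either can be reversed by a diffeomorphism of $C$ that fixes the other.

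The manifold $E$ is the orientation double cover of the compact Gieseking manifold $B$. The latter is the once-punctured torus bundle with monodromy $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, and it is an integer homology circle. The deck transformation preserves $\mu_0$ and reverses $\ell$, and $\mu_0$ maps to twice a generator of $H_1(B)$.

Let $W$ be the orientable interval bundle over $B$. Then $\partial W$ is the union of $E$ with the orientable interval bundle over the Klein bottle $\partial B$. The regular fiber and rational longitude of this piece are the slopes preserved and reversed by the deck transformation, namely $\mu_0$ and $\ell$. Hence $\partial W=E\cup C$.

In $H_1(\partial W)$, the class $\mu_0$ is twice the meridian of $J_{2,1}$, so this meridian generates $H_1(W)$. Attach a two-handle along it so as to undo the zero-surgery. The result is a smooth integer homology ball with boundary $Y$, and the cocore of the handle is a disk bounded by $J_{2,1}$.
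\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968).

\bibitem{CG} A.~J. Casson and C.~McA. Gordon, \emph{Cobordism of classical knots}, in \`A la recherche de la topologie perdue, Birkh\"auser, 1986.

\bibitem{CO} J.~C. Cha and K.~E. Orr, \emph{$L^2$-signatures, homology localization, and amenable groups}, Comm. Pure Appl. Math. 65 (2012).

\bibitem{ChG} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).

\bibitem{CDR} T.~D. Cochran, C.~W. Davis and A.~Ray, \emph{Injectivity of satellite operators in knot concordance}, J. Topol. 7 (2014).

\bibitem{CHH} T.~D. Cochran, S.~Harvey and P.~D. Horn, \emph{Higher-order signature cocycles for subgroups of mapping class groups and homology cylinders}, Int. Math. Res. Not. (2012).

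\bibitem{COT} T.~D. Cochran, K.~E. Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).

\bibitem{DKMPS} I.~Dai, S.~Kang, A.~Mallick, J.~Park and M.~Stoffregen, \emph{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, arXiv:2207.14187.

\bibitem{Davis} C.~W. Davis, \emph{Topological concordance of knots in homology spheres and the solvable filtration}, arXiv:1803.01086.

\bibitem{Hom} J.~Hom, \emph{Bordered Heegaard Floer homology and the tau-invariant of cable knots}, J. Topol. 7 (2014).

\bibitem{HKPS} J.~Hom, S.~Kang, J.~Park and M.~Stoffregen, \emph{Linear independence of rationally slice knots}, Geom. Topol. 26 (2022).

\bibitem{KP} S.~Kang and J.~Park, \emph{Torsion in the knot concordance group and cabling}, preprint, 2022.

\bibitem{KPT} S.~Kang, J.~Park and M.~Taniguchi, \emph{Smooth concordance of cables of the figure-eight knot}, arXiv:2505.03720.

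\bibitem{Kaw} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. 25 (2009).

\bibitem{Lev} J.~Levine, \emph{Invariants of knot cobordism}, Invent. Math. 8 (1969).

\bibitem{Lit} R.~A. Litherland, \emph{Signatures of iterated torus knots}, in Topology of low-dimensional manifolds, Lecture Notes in Math. 722, Springer, 1979.

\bibitem{Meier} J.~Meier, \emph{A note on cabled slice knots and reducible surgeries}, arXiv:1507.04562.

\bibitem{Mil} J.~Milnor, \emph{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem{Miy} K.~Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994).

\bibitem{Sch} W.~Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.

\bibitem{Wall} C.~T.~C. Wall, \emph{Non-additivity of the signature}, Invent. Math. 7 (1969).

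\end{thebibliography}

\end{document}
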